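\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FR}{\mathrm{F}\R^D}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\supp}{supp}

\title[Spectral gap on CAT(0) spaces]{Random Walks and Spectral Gap on Finite-Dimensional CAT(0) Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

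\begin{document}

\begin{abstract}
We prove that Euclidean actions are the only obstruction to a spectral gap in finite-dimensional nonpositive curvature. If a finitely generated group fixes a point whenever it acts on $\R^D$, then all of its fixed point free actions on complete CAT(0) spaces of dimension at most $D$ have a common spectral gap. The spaces need not be proper and the actions may be parabolic. It follows that, on proper spaces with bounded packing, random walks escape at a linear rate which does not depend on the action, with exponential error bounds and with no moment or symmetry assumption. The proof builds almost invariant measures out of the centers of random finite samples.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\G$ be a finitely generated group and let $\mu$ be a probability measure on $\G$ whose support generates it as a semigroup. The associated random walk is the product $Z_n=g_1\cdots g_n$ of independent elements of law $\mu$. When $\G$ acts by isometries on a space $X$ with a base point $o$, the first thing one wants to know about the sequence $Z_no$ is whether it leaves $o$ at a linear rate.

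For word metrics there is a general reason why it does. On a non-amenable group the averaging operator has a spectral gap, and the gap wins against the growth of balls \cite{Guivarch}. For other actions the known proofs go through the geometry at infinity. Fern\'os, L\'ecureux and Math\'eus \cite{FLM} obtain positive drift for essential non-elementary actions on finite-dimensional CAT(0) cube complexes, by first proving convergence to the Roller boundary. Le Bars \cite{LeBars} treats CAT(0) spaces in the presence of a rank one isometry. For proper or finite-dimensional CAT(0) spaces and symmetric measures with finite second moment, Izeki \cite{Izeki} shows that zero drift forces an invariant flat or a fixed point at infinity. These theorems concern one action at a time. On hyperbolic spaces, bounds which are uniform in the action have been studied by Fujiwara and Tanaka \cite{FujiwaraTanaka}.\\

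The purpose of this paper is to show that the spectral mechanism is also at work on finite-dimensional CAT(0) spaces, uniformly in the action, and to say exactly for which groups. Fix a finite symmetric generating set $S$ of $\G$. A probability measure $\nu$ on $X$ is \emph{$\eps$-invariant} if the total variation $\|s_*\nu-\nu\|$ is at most $\eps$ for all $s\in S$. An action is \emph{fixed point free} if no point of $X$ is fixed by the whole group; points at infinity are allowed to be fixed.

\begin{theorem}\label{main}
Let $\G$ be a finitely generated group and $D\geq 1$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every $\eps>0$, there is a fixed point free action of $\G$ on a complete CAT(0) space of dimension at most $D$ which has an $\eps$-invariant probability measure.
\item There is a fixed point free isometric action of $\G$ on $\R^D$.
\end{enumerate}
\end{theorem}

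Following \cite{HIJKW}, we say that $\G$ has \emph{property $\FR$} if (ii) fails. This holds for every $D$ if $\G$ has no infinite linear quotient, for instance if it is a torsion group or a simple group. It is much weaker than Kazhdan's property (T). The simple lattices in products of trees \cite{BurgerMozes} have it, although they act properly on square complexes. The next theorem says that such groups nevertheless behave like Kazhdan groups with respect to all the representations coming from finite-dimensional CAT(0) spaces.

\begin{theorem}\label{gap}
Assume that $\G$ has property $\FR$. There are $C,c>0$, depending only on $\G$, $\mu$ and $D$, with the following property. For every fixed point free action on a complete CAT(0) space $X$ of dimension at most $D$, and every invariant measure $\beta$ on $X$, the operator $P=\sum_g\mu(g)\,g$ on $L^2(X,\beta)$ satisfies
$$\|P^n\|\leq Ce^{-cn}\quad\text{for all }n.$$
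\end{theorem}

One may take for $\beta$ the counting measure on an orbit, or the volume of a Hadamard manifold with no lower curvature bound.

To pass from the gap to the drift we need some control on the size of balls. Say that $X$ has \emph{packing constant} $\Pi\geq2$ if every ball of radius $2$ is covered by $\Pi$ balls of radius $1$. Cube complexes of bounded valence and Hadamard manifolds with Ricci curvature bounded below are examples.

\begin{theorem}\label{drift}
Assume that $\G$ has property $\FR$. There are $C,c>0$, depending only on $\G$, $\mu$ and $D$, such that for every fixed point free action on a proper CAT(0) space $X$ of dimension at most $D$ and packing constant $\Pi$, and every $o\in X$,
$$\Ps\Big(d(o,Z_no)\leq \frac{c\,n}{\log \Pi}\Big)\leq C\,\Pi\, e^{-cn}.$$
In particular $\liminf_n \frac1n d(o,Z_no)\geq c/\log\Pi$ almost surely.\\
\end{theorem}

The work closest to ours is that of Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}, which builds on \cite{IzekiKarlsson} and identifies $\FR$ as the relevant hypothesis. For groups without fixed point free Euclidean actions they prove three things: a lower bound on the joint displacement in geodesically complete spaces of bounded geometry, a fixed point theorem when the group is amenable, and a dichotomy for the drift of symmetric walks with finite second moment. Theorem \ref{main} gives a common source for results of these three kinds. For the drift, Theorem \ref{drift} provides a bound which is uniform in the action and valid for every $\mu$. For the displacement, geodesic completeness is no longer needed.

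\begin{corollary}\label{kazhdan}
If $\G$ has property $\FR$, there is $c>0$ such that for every action as in Theorem \ref{drift} and every $o\in X$ we have $\max_{s\in S}d(o,so)\geq c/\log\Pi$.
\end{corollary}

In the fixed point theorem, the group no longer has to be amenable.

\begin{corollary}\label{coamenable}
Let $\G$ have property $\FR$ and act on a complete CAT(0) space of dimension at most $D$. If a co-amenable subgroup of $\G$ fixes a point, then so does $\G$.
\end{corollary}

Theorem \ref{main} also says something about groups without property $\FR$, since it applies to limits of generating sets. It is not known whether the finitely generated subgroups of a CAT(0) group which are not virtually abelian have uniformly exponential growth; see \cite{BCG,BreuillardFujiwara} for results in this direction. Any counterexample has to be of a special kind.

\begin{corollary}\label{limits}
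Let $\Lambda$ act properly and cocompactly on a proper CAT(0) space of dimension at most $D$. Let $(H_n,S_n)$ be marked subgroups of $\Lambda$ which converge to a marked group $G$, and whose growth rates tend to $1$. Then every infinite finitely generated subgroup of $G$ has a fixed point free action on $\R^D$.
\end{corollary}

We stress that this falls short of uniform exponential growth, because $G$ could be free. For the same reason our results do not bear on the Tits alternative for CAT(0) groups, and they do not contain the drift theorem of \cite{FLM}, which applies to free groups.\\

Let us describe the proof of Theorem \ref{main}. It is natural to rescale the actions, pass to a limit, and use the arguments of Adams--Ballmann \cite{AdamsBallmann} and Caprace--Lytchak \cite{CapraceLytchak}. The difficulty is that the measures may escape in a direction which the limit action fixes. The limit could be the product of a line with a tree, all the mass going to one end of the line, and then the measures say nothing about the tree. This does not matter for an amenable group, which has new invariant measures on each limit space, but it does matter here.

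We therefore improve the measures before taking any limit. Given an almost invariant measure and a base point $x$, we draw a finite sample and take a suitable center of it. The law of this center is again almost invariant, and Helly's theorem shows that the center makes an angle of at most about $\pi/2$, seen from $x$, with nearly all the original points (\S\ref{samples}). We repeat this a bounded number of times, and choose $x$ by a fixed point theorem so that it is balanced with respect to the very measures that it generates. By Jung's inequality most of the mass must then be close to $x$. This forces the displacement of $x$ to be visible in the distances to the points of the measure (\S\ref{basepoint}). In the limit these distances form a nonzero harmonic cocycle, from which we extract an action on $\R^D$ (\S\ref{euclid}).

Barycenters of almost invariant measures were used by Besson, Courtois and Gallot \cite{BCG} in pinched negative curvature. Harmonic cocycles obtained by rescaling go back to Mok, Korevaar--Schoen \cite{KorevaarSchoen} and Shalom \cite{Shalom}. Lemma \ref{sampling} is the sampling lemma of randomized linear programming \cite{GartnerWelzl}, transposed to CAT(0) spaces.

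\section{Generalities about Random Walks}

Throughout, $\G$ is generated by the finite symmetric set $S$, and the support of $\mu$ generates $\G$ as a semigroup. All actions are isometric.

\begin{convention}
Measures on a complete metric space are Borel, $\sigma$-finite and carried by a separable subset. For a finite signed measure, $\|\cdot\|$ is the total mass of its absolute value. Balls are closed.
\end{convention}

A probability measure is then tight. Restricting it to a large compact set and normalizing, we can replace an $\eps$-invariant probability measure by a $2\eps$-invariant one with compact support.

The following standard lemma is stated with attention to what the constants depend on.

\begin{lemma}\label{operator}
For every $\eps\in(0,1)$ there are $C,c>0$, depending only on $\G,S,\mu$ and $\eps$, such that the following holds. If $\G$ acts on $X$ with no $\eps$-invariant probability measure, and $\beta$ is an invariant measure, then $\|P^n\|\leq Ce^{-cn}$ on $L^2(X,\beta)$.
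\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector and $\nu=|\xi|^2\beta$. By Cauchy--Schwarz, $\|s_*\nu-\nu\|\leq 2\|s\xi-\xi\|$. Hence there is $s\in S$ with $\|s\xi-\xi\|\geq\eps/2$, so that $\|\xi+s\xi\|\leq 2\sqrt{1-\eps^2/16}$.

Choose $k\geq1$ and $a>0$ such that $\frac1{k+1}\sum_{j=0}^k\mu^{*j}$ gives mass at least $a$ to each element of $S\cup\{e\}$. The operator $Q=\frac1{k+1}\sum_{j=0}^kP^j$ has norm at most $\theta=1-2a+2a\sqrt{1-\eps^2/16}<1$. Now $Q^i$ is a convex combination of $P^0,\dots,P^{ki}$, and some coefficient, say that of $P^j$, is at least $1/(ki+1)$. Since $P$ preserves nonnegative functions, $|P^j\xi|\leq (ki+1)\,Q^i|\xi|$. As $\|P\|\leq1$, we get $\|P^n\|\leq(ki+1)\theta^i$ for all $n\geq ki$.
\end{proof}

\section{General Facts about CAT(0) Spaces}

In this section $X$ is a complete CAT(0) space. Our references are \cite{BridsonHaefliger,Sturm,Bacak}.

\subsection{Convex Functions}\label{convex}

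A decreasing sequence of nonempty bounded closed convex sets has nonempty intersection. So a continuous convex function attains its infimum on every ball.

For $a>0$, a function $F$ is \emph{$a$-convex} if $t\mapsto F(\gamma(t))-at^2/2$ is convex for each unit speed geodesic $\gamma$. For example $\frac12d(\cdot,y)^2$ is $1$-convex. A continuous $a$-convex function has a unique minimizer $x$, and
\begin{equation}\label{growth}
F(p)\geq F(x)+\tfrac a2\,d(p,x)^2\quad\text{for all }p.
\end{equation}
Adding two instances of \eqref{growth}, we see that if two $a$-convex functions differ by an $L$-Lipschitz function, then their minimizers are at distance at most $L/a$.

Let $B$ be convex and $1$-Lipschitz, and $h>0$. The \emph{resolvent} $J_hx$ is the minimizer of $B+\frac1{2h}d(x,\cdot)^2$. The map $J_h$ is $1$-Lipschitz \cite[Theorem 2.2.22]{Bacak}. By \eqref{growth},
\begin{equation}\label{resolvent}
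B(J_hx)\leq B(x)-\tfrac1h\,d(x,J_hx)^2,\quad\text{hence}\quad d(x,J_hx)\leq h.
\end{equation}

The \emph{barycenter} of a finite family of points minimizes the average of the squared distances to them. The value of a continuous convex function at the barycenter is at most its average on the family \cite[Theorem 6.2]{Sturm}. We also use the quadruple inequality \cite[Proposition 2.4]{Sturm}:
\begin{equation}\label{quadruple}
d(p,q')^2+d(p',q)^2\leq d(p,q)^2+d(p',q')^2+2\,d(p,p')\,d(q,q').
\end{equation}

\subsection{Dimension}

The \emph{dimension} of $X$ is the supremum of the covering dimensions of its compact subsets. It agrees with Kleiner's geometric dimension \cite[Theorem A]{Kleiner}.

\begin{theorem}\label{dimension}
Let $X$ have dimension at most $D$.
\begin{enumerate}[(i)]
\item \textup{(Helly's theorem, \cite{Kleiner,Ivanov})} If a finite family of open convex sets has empty intersection, then so does some subfamily with at most $D+1$ members.
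\item \textup{(Jung's inequality, \cite[Theorem 1.3]{CapraceLytchak})} A subset of diameter $\delta$ has circumradius at most $\delta\sqrt{D/(2D+2)}$.
\item \textup{(\cite[Lemma 11.1]{Lytchak}, \cite[Proposition 6]{IzekiKarlsson})} An ultralimit of such spaces is a complete CAT(0) space of dimension at most $D$.
\end{enumerate}
\end{theorem}

Given $p_0,\dots,p_k\in X$, we get a continuous map $\sigma$ from the standard simplex $\Delta^k$ to $X$ by coning geodesically to one vertex after another. We call it the \emph{geodesic simplex} on these points. Every convex function $f$ satisfies $f(\sigma(t))\leq\sum_it_if(p_i)$.

\begin{lemma}\label{width}
There is $\delta_D>0$ such that, if $X$ has dimension at most $D$, every continuous map $\sigma:\Delta^{D+1}\to X$ has a fiber of diameter at least $\delta_D$.
\end{lemma}

\begin{proof}
Since $\Delta^{D+1}$ has dimension $D+1$, there is $\delta_D$ such that every finite open cover by sets of diameter less than $\delta_D$ has multiplicity at least $D+2$. If all fibers of $\sigma$ have diameter less than $\delta_D$, then by compactness so do the preimages of small enough sets. Pulling back a fine cover of the image of multiplicity at most $D+1$ gives a contradiction.
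\end{proof}

\subsection{Displacement}

If $\G$ acts on $X$, we set
$$\ell(p)=\Big(\frac1{|S|}\sum_{s\in S}d(p,sp)^2\Big)^{1/2}.$$
This function is continuous and convex. If the action is fixed point free, it has a positive minimum on each ball.

\begin{lemma}\label{harmonicpoint}
If $x$ minimizes $\ell$, then $x$ is the barycenter of the family $(sx)_{s\in S}$.
\end{lemma}

\begin{proof}
Let $F(p)=\frac1{|S|}\sum_sd(p,sx)^2$, so that $F(x)=\ell(x)^2$. By \eqref{quadruple},
$$d(x,sx)^2+d(p,sp)^2\leq d(x,sp)^2+d(p,sx)^2+2d(x,p)^2.$$
Averaging over the symmetric set $S$ and using $\ell(p)\geq\ell(x)$, we get $F(p)\geq F(x)-d(x,p)^2$. As $F$ is convex, it is minimal at $x$.
\end{proof}

\section{Centers of Random Samples}\label{samples}

From now on $X$ is a complete CAT(0) space of dimension at most $D$.

\subsection{The Center of a Marked Sample}

A \emph{marked sample} is a finite family $\omega=(y_i,t_i)_{i}$ in $X\times\R$. We associate to it the convex function
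$$f_\omega(p)=\max_i\big(d(p,y_i)-t_i\big).$$
Its sublevel sets are bounded, so it has a minimum value $v(\omega)$.

\begin{lemma}\label{center}
The function $f_\omega$ has a unique minimizer $z(\omega)$. It depends continuously on $\omega$, and lies in every ball containing all the $y_i$.
\end{lemma}

\begin{proof}
Suppose that $f_\omega\leq v(\omega)+\delta$ at two distinct points $p,q$. Put $a_i=t_i+v(\omega)+\delta$ and $a=\max_i a_i$. The midpoint $u$ of $[p,q]$ satisfies $d(u,y_i)^2\leq a_i^2-d(p,q)^2/4$, so $d(u,y_i)\leq a_i-d(p,q)^2/(8a)$. Since $f_\omega(u)\geq v(\omega)$, we get $d(p,q)^2\leq 8a\delta$. This gives uniqueness. It also gives continuity, because $f_\omega$ varies continuously in the uniform norm. Finally, projecting to a ball which contains the $y_i$ does not increase $f_\omega$.
\end{proof}

We call $z(\omega)$ the \emph{center} of $\omega$. It is equivariant under isometries. When all marks vanish it is the circumcenter, and $v(\omega)$ is the circumradius.

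\begin{lemma}\label{sampling}
Let $(y_0,t_0),\dots,(y_r,t_r)$ be independent with the same law, and let $\omega$ consist of the last $r$ of them. Then
$$\Ps\big(d(z(\omega),y_0)-t_0>v(\omega)\big)\leq\frac{D+1}{r+1}.$$
\end{lemma}

\begin{proof}
Write $\omega^+$ for the whole family and $\omega^j$ for the family with the index $j$ removed. The open convex sets $\{d(\cdot,y_i)-t_i<v(\omega^+)\}$ have empty intersection. By Helly's theorem, this is already true for a set $I$ of at most $D+1$ indices. If $j\notin I$, then $v(\omega^j)=v(\omega^+)$, so $z(\omega^j)=z(\omega^+)$ by uniqueness, and $d(z(\omega^j),y_j)-t_j\leq v(\omega^j)$. Thus this inequality fails for at most $D+1$ values of $j$. All $r+1$ values have the same probability of failure.
\end{proof}

\subsection{The Law of the Center}

Let $\nu$ be a compactly supported probability measure, $x\in X$ and $\tau>0$. Denote by $\nu^{x,\tau}$ the law of $(y,\,d(x,y)+\tau U)$, where $y$ has law $\nu$ and $U$ is independent and uniform in $[0,1]$.

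\begin{definition}
For a fixed integer $r$, we let $\mathcal Z(\nu;x,\tau)$ be the law of the center of a sample of $r$ independent points of law $\nu^{x,\tau}$.
\end{definition}

The role of $U$ is to hide the dependence on $x$. How much of it is needed is governed by
$$V(x,\nu)=\max_{s\in S}\int|d(sx,y)-d(x,y)|\,d\nu(y),$$
which is the part of the displacement of $x$ that can be seen from $\nu$.

\begin{lemma}\label{law}
Let $\nu'=\mathcal Z(\nu;x,\tau)$.
\begin{enumerate}[(i)]
\item If $\nu$ is $\eps$-invariant, then $\nu'$ is $r\big(\eps+2V(x,\nu)/\tau\big)$-invariant.
\item The set of pairs $(y,z)$ with $d(z,y)>d(x,y)+\tau$ has $\nu\otimes\nu'$-measure at most $(D+1)/(r+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\G$ act trivially on the marks, so that $s_*(\nu^{x,\tau})=(s_*\nu)^{sx,\tau}$. The distance from this measure to $\nu^{sx,\tau}$ is at most $\eps$. The uniform measures on $[a,a+\tau]$ and $[a',a'+\tau]$ are at distance at most $2|a-a'|/\tau$, so $\|\nu^{sx,\tau}-\nu^{x,\tau}\|\leq2V(x,\nu)/\tau$. Taking $r$-fold products multiplies these bounds by at most $r$, and pushing forward by the equivariant map $z$ does not increase them. This proves (i).

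Since $t_i\geq d(x,y_i)$, we have $v(\omega)\leq f_\omega(x)\leq0$. Also $t_0\leq d(x,y_0)+\tau$. So (ii) follows from Lemma \ref{sampling}.
\end{proof}

\section{Choosing the Base Point}\label{basepoint}

This section contains the main step of the paper.

\begin{proposition}\label{key}
There is a constant $C=C(D)$ with the following property. Suppose that the action of $\G$ on $X$ is fixed point free and has a compactly supported $\eps$-invariant probability measure, where $0<\eps\leq 1/C$. Then there are a point $x\in X$ and a compactly supported $C\eps$-invariant probability measure $m$ such that
\begin{enumerate}[(i)]
\item $\ell(p)\geq\ell(x)-C\eps\,d(x,p)$ for every $p\in X$;
\item $\ell(x)\leq C\,V(x,m)$.
\end{enumerate}
\end{proposition}

The following constants depend only on $D$:
\begin{gather*}
\gamma=\frac1{4D+4},\qquad q=400(D+1)^2,\qquad N=200q^2,\qquad r=N^2(D+1),\\
C_1=(3Nr)^N,\qquad \kappa=(\gamma/100)^2,\qquad C_2=2C_1/\kappa^2,\qquad C_3=2D(27C_1+8C_2+8).
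\end{gather*}
We will prove the proposition with $C=C_3$. Put $\lambda=C_2\eps$, and let $m_1$ be the given measure.

\subsection{A Fixed Point Construction}

Given $x\in X$ and $\tau>0$, define inductively
$$\overline m_i=\frac{m_1+\dots+m_i}i,\qquad m_{i+1}=\mathcal Z(\overline m_i;x,\tau),$$
and let $M(x,\tau)=\overline m_N$. Choose a ball $B(o,R_0)$ which contains the support of $m_1$. By Lemma \ref{center} it contains the supports of all the $m_i$.

In the other direction, let $m$ be a probability measure on $B(o,R_0)$ and $\tau>0$. Put $R=2D\tau$. Let $w$ be the continuous function which is $0$ on $[0,R]$, affine on $[R,2R]$ and $1$ on $[2R,\infty)$, and let $\varphi(u)=\int_0^uw$. Then $\varphi$ is convex, nondecreasing and $1$-Lipschitz, with $u-2R\leq\varphi(u)\leq u$. So the function
$$B(p)=\int\varphi(d(p,y))\,dm(y)$$
is convex, nonnegative and $1$-Lipschitz. Set
$$A=\ell(o)+\lambda R_0,\qquad \tau_1=1+\sqrt{|S|}\,A/\eps,\qquad R_1=R_0+4D\tau_1+A/\lambda,$$
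and define $x(m,\tau)$ to be the minimizer of
$$\Psi(p)=\ell(p)+\lambda B(p)+\frac{\eps}{2(R_1+1)}\,d(p,o)^2.$$
The last term is only there to make $\Psi$ strongly convex. It is $\eps$-Lipschitz on $B(o,R_1+1)$. Finally, choose $\tau_0\in(0,1)$ so small that
\begin{equation}\label{tauzero}
C_3\tau_0<\min_{B(o,R_1)}\ell .
\end{equation}

\begin{lemma}\label{fixedpoint}
There are $x\in B(o,R_1)$, $\tau>0$ and a compactly supported $m$ such that
$$x=x(m,\tau),\qquad m=M(x,\tau),\qquad \tau=\max\big(\tau_0,\,V(x,m)/\eps\big).$$
\end{lemma}

\begin{proof}
Let $\tau\in[\tau_0,\tau_1]$ and $x=x(m,\tau)$. We have $\Psi(x)\leq\Psi(o)\leq A$, and the three terms of $\Psi$ are nonnegative. From $\lambda B(x)\leq A$ we get $d(x,o)\leq R_0+2R+A/\lambda\leq R_1$. From $\ell(x)\leq A$ we get $V(x,m)\leq\sqrt{|S|}\,A$, so $V(x,m)/\eps\leq\tau_1$.

All the marks used to build $M(x,\tau)$ therefore lie in $[0,R_0+R_1+\tau_1]$. Let $K_1=\supp m_1$, and let $K_{i+1}$ be the union of $K_i$ with the set of centers of $r$-point samples from $K_i$ having such marks. By Lemma \ref{center} these sets are compact and contained in $B(o,R_0)$. We obtain a map
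$$(m,\tau)\longmapsto\Big(M(x,\tau),\ \max\big(\tau_0,V(x,m)/\eps\big)\Big),\qquad x=x(m,\tau),$$
from the compact convex set $\Prob(K_N)\times[\tau_0,\tau_1]$ to itself.

This map is continuous for the weak topology. Indeed, the functions $y\mapsto\varphi(d(p,y))$, for $p\in B(o,R_1)$, are uniformly bounded and equicontinuous on $K_N$. Hence $\Psi$ depends continuously on $(m,\tau)$, uniformly on $B(o,R_1)$, and so does its minimizer by \eqref{growth}. The function $V$ is continuous, and $M$ is continuous by Lemma \ref{center}. The Schauder--Tychonoff theorem provides a fixed point.
\end{proof}

For the rest of the section we fix $x$, $m$ and $\tau$ as in Lemma \ref{fixedpoint}, together with the corresponding $m_i$, $R$ and $B$.

\subsection{Invariance and Balance}

\begin{lemma}\label{invariance}
The measure $m$ is $C_1\eps$-invariant.
\end{lemma}

\begin{proof}
Since $\overline m_i\leq Nm$, we have $V(x,\overline m_i)\leq NV(x,m)\leq N\eps\tau$. If $m_1,\dots,m_i$ are $(3Nr)^i\eps$-invariant, then by Lemma \ref{law}(i) the measure $m_{i+1}$ is $r((3Nr)^i+2N)\eps$-invariant, hence $(3Nr)^{i+1}\eps$-invariant.
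\end{proof}

As $x$ minimizes $\Psi$, we have
\begin{equation}\label{slope}
\ell(p)\geq\ell(x)-(\lambda+\eps)\,d(x,p)
\end{equation}
when $d(x,p)\leq1$, and then for all $p$ by convexity. This is assertion (i) of the proposition. Although $B$ has a small weight in $\Psi$, it is also nearly minimal at $x$. The reason is that it can be decreased at almost no cost in displacement.

\begin{lemma}\label{balance}
If $0<\rho\leq\sqrt\kappa$ and $d(x,p)\leq\rho$, then $B(p)\geq B(x)-\gamma\rho/50$.
\end{lemma}

\begin{proof}
Let $0<h\leq1$, let $J=J_h$ be the resolvent of $B$, and put $\delta=d(x,Jx)\leq h$. For $s\in S$, the function $B\circ s^{-1}$ is given by the same formula as $B$, with $s_*m$ in place of $m$. So $B\circ s^{-1}-B$ is $C_1\eps$-Lipschitz. Now $sJx$ minimizes $B\circ s^{-1}+\frac1{2h}d(sx,\cdot)^2$, so by \S\ref{convex} it is within $hC_1\eps$ of $J(sx)$. Since $J$ is $1$-Lipschitz, it follows that $\ell(Jx)\leq\ell(x)+hC_1\eps$. With \eqref{resolvent} we get
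$$0\leq\Psi(Jx)-\Psi(x)\leq hC_1\eps-\lambda\delta^2/h+\eps h .$$
Therefore $(\delta/h)^2\leq 2C_1\eps/\lambda=\kappa^2$. By the definition of $Jx$,
$$B(p)+\frac{\rho^2}{2h}\geq B(Jx)\geq B(x)-\kappa h.$$
Taking $h=\rho/\sqrt\kappa$ gives $B(p)\geq B(x)-\frac32\sqrt\kappa\,\rho$, and $\frac32\sqrt\kappa<\gamma/50$.
\end{proof}

\subsection{Concentration near the Base Point}

\begin{lemma}\label{near}
We have $m(B(x,2R))\geq9/10$.
\end{lemma}

\begin{proof}
Suppose not. Then $W=\int w(d(x,y))\,dm(y)\geq1/10$. Let $\theta$ be the probability measure with density $w(d(x,\cdot))/W$ with respect to $m$. It is carried by points at distance at least $R$ from $x$. Call a pair of such points \emph{good} if the cosine of their comparison angle at $x$ is at least $-1/(2D)$.

A pair $(y,z)$ with $d(z,y)\leq d(x,y)+\tau$ is good. Indeed, writing $a=d(x,y)$ and $b=d(x,z)\geq R=2D\tau$, the cosine is at least
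$$\frac{a^2+b^2-(a+\tau)^2}{2ab}\geq-\frac\tau b\geq-\frac1{2D}.$$
For $i<j$ we have $m_i\leq N\overline m_{j-1}$. So by Lemma \ref{law}(ii), the pairs which are at distance at least $R$ from $x$ and are not good have $m_i\otimes m_j$-measure at most $N(D+1)/(r+1)\leq1/N$. The terms with $i=j$ have total weight $1/N$ in $m\otimes m$. Hence a pair of law $\theta\otimes\theta$ fails to be good with probability at most $100\cdot 2/N=1/q^2$.

Fix a small $\rho>0$, and denote by $\hat y$ the point of $[x,y]$ at distance $\rho$ from $x$. Let $y_1,\dots,y_q$ be independent of law $\theta$. Let $p$ and $v$ be the circumcenter and the circumradius of $\hat y_1,\dots,\hat y_q$, and let $E=\{y: d(p,\hat y)>v\}$. With probability at least $1/2$, all the pairs $(y_i,y_j)$ are good. By Lemma \ref{sampling} with zero marks, the expectation of $\theta(E)$ is at most $(D+1)/(q+1)\leq\gamma/100$. So $\theta(E)\leq\gamma/10$ with probability at least $9/10$. Fix a sample for which both events occur.

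By comparison, $d(\hat y_i,\hat y_j)^2\leq(2+1/D)\rho^2$. Jung's inequality gives
$$v\leq\rho\sqrt{\frac{2D+1}{2D+2}}\leq(1-\gamma)\rho.$$
Thus $d(p,y)\leq d(x,y)-\gamma\rho$ for $y\notin E$. We also have $d(x,p)\leq\rho$ by Lemma \ref{center}. Since $w$ is $1/R$-Lipschitz,
\begin{align*}
B(p)-B(x)&\leq W\int\big(d(p,y)-d(x,y)\big)\,d\theta(y)+\frac{\rho^2}{2R}\\
&\leq W\Big(-\gamma\rho\,\big(1-\tfrac\gamma{10}\big)+\tfrac\gamma{10}\,\rho\Big)+\frac{\rho^2}{2R}
\leq-\frac{2}{25}\,\gamma\rho+\frac{\rho^2}{2R}.
\end{align*}
For $\rho$ small enough this contradicts Lemma \ref{balance}.
\end{proof}

An almost invariant measure which is mostly carried by a ball has an almost fixed center.

\begin{lemma}\label{almostfixed}
There is $x'\in B(x,8R)$ with $\ell(x')\leq27C_1\eps R$.
\end{lemma}

\begin{proof}
Let $\psi$ be the $C^1$ function equal to $u^2/2$ on $[0,12R]$ and affine beyond, and let $F(p)=\int\psi(d(p,y))\,dm(y)$. This function is convex. If $d(p,x)=8R$, then Lemma \ref{near} gives
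$$F(p)-F(x)\geq\tfrac9{10}(18R^2-2R^2)-\tfrac1{10}\cdot 12R\cdot8R>0.$$
So $F$ has a global minimizer $x'$ in $B(x,8R)$. On $B(x,10R)$ the function $F$ is $\frac9{10}$-convex, again by Lemma \ref{near}. Writing $t=d(p,x')$, we deduce that $F(p)-F(x')\geq\frac9{20}t^2$ if $t\leq2R$, and by convexity that $F(p)-F(x')\geq\frac9{10}Rt$ if $t\geq2R$.

Take $p=sx'$ with $s\in S$. This point minimizes $F\circ s^{-1}$, which differs from $F$ by a $12RC_1\eps$-Lipschitz function. Hence $F(p)-F(x')\leq12RC_1\eps t$. Since $12C_1\eps<9/10$, we must have $t\leq2R$, and then $t\leq27C_1\eps R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
It remains to prove (ii). By \eqref{slope} and Lemma \ref{almostfixed},
$$\ell(x)\leq\ell(x')+8R(\lambda+\eps)\leq(27C_1+8C_2+8)\,\eps R=C_3\eps\tau .$$
In view of \eqref{tauzero}, this excludes $\tau=\tau_0$. So $\eps\tau=V(x,m)$.
\end{proof}

\section{The Euclidean Action}\label{euclid}

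We now prove a slightly more precise form of the main implication of Theorem \ref{main}.

\begin{theorem}\label{sequence}
Let $\G$ have fixed point free actions on complete CAT(0) spaces $X_n$ of dimension at most $D$, with $\eps_n$-invariant probability measures, where $\eps_n\to0$. Then $\G$ has a fixed point free action on $\R^D$. Every element which acts trivially on $X_n$ for all large $n$ acts trivially on $\R^D$.
\end{theorem}

We may assume that the measures have compact support. Let $x_n$ and $m_n$ be given by Proposition \ref{key}, and rescale $X_n$ so that $\ell(x_n)=1$. Fix a non-principal ultrafilter $\mathcal U$ on $\N$, and let $(Y,x)$ be the ultralimit of the $(X_n,x_n)$. It has dimension at most $D$, and $\G$ acts on it. By Proposition \ref{key}(i), the point $x$ minimizes $\ell$ on $Y$.

\subsection{A Harmonic Cocycle}

Consider the uniformly bounded sequences $f=(f_n)$ of Borel functions $f_n:X_n\to\R$, with the form
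$$\langle f,f'\rangle=\lim_{\mathcal U}\int f_nf'_n\,dm_n .$$
Let $\mathcal H$ be the pre-Hilbert space obtained by dividing out the null vectors. For each $g\in\G$ we have $\|g_*m_n-m_n\|\to0$. So $\pi(g)f=(f_n\circ g^{-1})$ defines an orthogonal representation on $\mathcal H$, which fixes the constant $\one$. If $f$ has a representative with values in $[0,K]$, then
\begin{equation}\label{positive}
\|f\|^2\leq K\langle f,\one\rangle .
\end{equation}

For a point $p=(p_n)$ of $Y$, let $\Phi(p)\in\mathcal H$ be the class of the sequence of functions $y\mapsto d(p_n,y)-d(x_n,y)$. The map $\Phi$ is well defined and $1$-Lipschitz, and $\Phi(gp)=\pi(g)\Phi(p)+\Phi(gx)$. In other words, $\Phi$ is equivariant for the affine isometric action $g\cdot f=\pi(g)f+\Phi(gx)$.

The function $b(p)=\langle\Phi(p),\one\rangle$ is convex and $1$-Lipschitz on $Y$. It satisfies $b(gp)=b(p)+\chi(g)$, where $\chi(g)=b(gx)$ is a homomorphism from $\G$ to $\R$. If $\chi\neq0$, then $\G$ acts on $\R^D$ by translations in one direction and Theorem \ref{sequence} is proved. So we assume from now on that $b$ is $\G$-invariant.

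\begin{lemma}\label{energy}
For every $f\in\mathcal H$ we have $\sum_{s\in S}\|s\cdot f-f\|^2\geq C^{-2}$.
\end{lemma}

\begin{proof}
Let $\overline x_n$ be the barycenter of $(sx_n)_{s\in S}$. The ultralimit of these points is the barycenter of $(sx)_{s\in S}$, which is $x$ by Lemma \ref{harmonicpoint}. Moreover $d(\overline x_n,y)\leq\frac1{|S|}\sum_sd(sx_n,y)$ for all $y\in X_n$. Hence $\sum_s\Phi(sx)$ has a nonnegative representative. Its inner product with $\one$ is $\sum_s\chi(s)=0$, so \eqref{positive} gives $\sum_s\Phi(sx)=0$.

Since $\pi(s)^{-1}\Phi(sx)=-\Phi(s^{-1}x)$ and $S$ is symmetric, it follows that
$$\sum_s\langle\Phi(sx),\pi(s)f-f\rangle=0 .$$
As $s\cdot f-f=\Phi(sx)+(\pi(s)f-f)$, we get $\sum_s\|s\cdot f-f\|^2\geq\sum_s\|\Phi(sx)\|^2$. By Proposition \ref{key}(ii) we have $V(x_n,m_n)\geq1/C$ for every $n$. So $\|\Phi(sx)\|\geq1/C$ for some $s\in S$.
\end{proof}

\subsection{Bounding the Dimension}

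A priori the orbit $\Phi(\G x)$ could span an infinite-dimensional space. To remedy this we move $x$ by the resolvents of $b$, which makes $\Phi$ almost affine on the simplices spanned by the orbit. For $h\in\N$ positive, let $u_h=J_hx$. The map $J_h$ is equivariant and $1$-Lipschitz, so $d(gu_h,g'u_h)\leq d(gx,g'x)$ for all $g,g'\in\G$.

\begin{lemma}\label{affine}
Fix $g_0,\dots,g_k\in\G$, and let $\sigma_h$ be the geodesic simplex on the points $g_iu_h$. Then, uniformly in $t\in\Delta^k$,
$$\lim_{h\to\infty}\Big\|\sum_it_i\Phi(g_iu_h)-\Phi(\sigma_h(t))\Big\|=0 .$$
\end{lemma}

\begin{proof}
The function $F=b+\frac1{2h}d(x,\cdot)^2$ is minimal at $u_h$. Put $a(g)=F(gu_h)-F(u_h)\geq0$. Using the invariance of $b$ and then \eqref{quadruple},
\begin{align*}
a(g)+a(g^{-1})&=\frac{d(x,gu_h)^2+d(gx,u_h)^2-d(x,u_h)^2-d(gx,gu_h)^2}{2h}\\
&\leq\frac{d(x,gx)\,d(u_h,gu_h)}h\leq\frac{d(x,gx)^2}h .
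\end{align*}

Let $f=\sum_it_i\Phi(g_iu_h)-\Phi(\sigma_h(t))$. The simplex $\sigma_h$ is an ultralimit of geodesic simplices of the spaces $X_n$, where distance functions are convex. So $f$ has a representative with values in $[0,K]$, where $K=1+\max_{i,j}d(g_ix,g_jx)$. Since $F-b$ is convex,
\begin{align*}
\langle f,\one\rangle&=\sum_it_ib(g_iu_h)-b(\sigma_h(t))\leq\sum_it_iF(g_iu_h)-F(\sigma_h(t))\\
&\leq\sum_it_ia(g_i)\leq\frac1h\max_id(x,g_ix)^2 .
\end{align*}
We conclude by \eqref{positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sequence}]
For a finitely supported $\alpha:\G\to\R$, write $\Phi_h(\alpha)=\sum_g\alpha(g)\Phi(gu_h)$. When $\sum_g\alpha(g)=0$, the norm of this vector is bounded independently of $h$, and
$$Q(\alpha)=\lim_{h\to\mathcal U}\|\Phi_h(\alpha)\|^2$$
defines a nonnegative quadratic form which is invariant under left translations. Let $E$ be the affine space of functions $\alpha$ with sum $1$, modulo the kernel of $Q$. It is a Euclidean affine space, possibly of infinite dimension, on which $\G$ acts isometrically. Elements which act trivially on $Y$ act trivially on $E$. If $\alpha$ has sum $1$, then $\Phi_h(s\alpha)=s\cdot\Phi_h(\alpha)$, so Lemma \ref{energy} gives $\sum_sQ(s\alpha-\alpha)\geq C^{-2}$. Thus the action on $E$ is fixed point free.

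Suppose that $\dim E>D$. Then there are $g_0,\dots,g_{D+1}\in\G$ which are affinely independent in $E$. So there is $c>0$ such that, for arbitrarily large $h$ and all $t,t'\in\Delta^{D+1}$,
$$\Big\|\sum_i(t_i-t'_i)\Phi(g_iu_h)\Big\|\geq c\,|t-t'| .$$
If $\sigma_h(t)=\sigma_h(t')$, then the left side is at most twice the error in Lemma \ref{affine}. Hence for such $h$ large enough, all fibers of $\sigma_h$ have diameter less than $\delta_D$. This contradicts Lemma \ref{width} applied to $Y$.

So $\dim E\leq D$. Adding a trivial factor if necessary, we get an action on $\R^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{sequence} shows that (i) implies (ii). Conversely, for any action on $\R^D$, the normalized Lebesgue measure on a large enough ball is $\eps$-invariant.
\end{proof}

\begin{remark}
The bound on the dimension is necessary. An infinite finitely generated amenable torsion group, such as the first Grigorchuk group, has property $\FR$ for every $D$. It acts on a Hilbert space without fixed point, and its orbits carry $\eps$-invariant probability measures for every $\eps>0$.
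\end{remark}

\section{Positivity of the Drift}

\begin{proof}[Proof of Theorem \ref{gap}]
By Theorem \ref{main}, there is $\eps\in(0,1)$, depending only on $\G$, $S$ and $D$, such that none of the actions considered has an $\eps$-invariant probability measure. Apply Lemma \ref{operator}.
\end{proof}

The passage from the gap to the drift is the classical one \cite{Guivarch}. Since the orbit need not be discrete, we use a Haar measure in place of the counting measure.

\begin{proof}[Proof of Theorem \ref{drift}]
Let $\overline\G$ be the closure of the image of $\G$ in $\Isom(X)$. As $X$ is proper, $\overline\G$ is locally compact and acts properly. Let $\beta$ be the image of a left Haar measure under $g\mapsto go$. It is invariant and finite on bounded sets. It gives the same mass $\beta_0>0$ to all balls of radius $2$ centered on $\overline\G o$.

Let $t\geq0$. Since $X$ is geodesic, induction on the radius shows that $B(o,t+2)$ is covered by at most $\Pi^{t+2}$ balls of radius $1$. Each of these which meets $\overline\G o$ lies in a ball of radius $2$ centered on $\overline\G o$. So $\beta(B(o,t+2))\leq\Pi^{t+2}\beta_0$.

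If $d(o,go)\leq t$, then $gB(o,2)\subset B(o,t+2)$. Therefore
$$\beta_0\,\Ps\big(d(o,Z_no)\leq t\big)\leq\big\langle P^n\one_{B(o,2)},\one_{B(o,t+2)}\big\rangle\leq\|P^n\|\,\beta_0\,\Pi^{1+t/2}.$$
By Theorem \ref{gap}, we can choose $C$ and $c$ with $\|P^n\|\leq Ce^{-2cn}$. Taking $t=cn/\log\Pi$ gives the stated estimate. The last assertion follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kazhdan}]
Apply Theorem \ref{drift} to the uniform measure on $S$, for which $d(o,Z_no)\leq n\max_{s\in S}d(o,so)$.
\end{proof}

\section{Amenability and Limits of Marked Groups}

\begin{proof}[Proof of Corollary \ref{coamenable}]
Let $H<\G$ be co-amenable and fix a point $o$. By Reiter's criterion, $\G/H$ carries an $\eps$-invariant probability measure for every $\eps>0$. Push these measures to $X$ by $gH\mapsto go$. Theorem \ref{main} shows that the action cannot be fixed point free.
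\end{proof}

Recall that marked groups $(H_n,S_n)$, with $S_n$ ordered tuples of the same length, converge to $G$ if each word in the generators is trivial in $G$ when it is trivial in $H_n$ for infinitely many $n$, and is trivial in $H_n$ for all large $n$ when it is trivial in $G$. The growth rate of $(H_n,S_n)$ is $\lim_j|B_n(j)|^{1/j}$, where $B_n(j)$ is the ball of radius $j$ in the word metric.

\begin{proof}[Proof of Corollary \ref{limits}]
As the growth rates tend to $1$, there are radii $j_n$ such that $|B_n(j_n+1)|/|B_n(j_n)|\to1$. The uniform measures on the balls $B_n(j_n)$ are then asymptotically invariant under every fixed word in the generators. So are their images in the space $X$ on which $\Lambda$ acts, under an orbit map.

Let $K<G$ be an infinite subgroup generated by finitely many words, and let $F$ be the free group on these words. Evaluating them in $H_n$ gives a sequence of actions of $F$ on $X$. The point stabilizers of $\Lambda$ are finite of bounded order. So if infinitely many of these actions had a fixed point, $K$ would be finite. Hence Theorem \ref{sequence} applies, and gives a fixed point free action of $F$ on $\R^D$. An element of the kernel of $F\to K$ is trivial in $H_n$ for all large $n$, so this action factors through $K$.
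\end{proof}

\begin{remark}
The proof only uses that $H_n$ carries an $\eps_n$-invariant probability measure with $\eps_n\to0$. Under this weaker assumption too, the limit group contains no infinite finitely generated subgroup which is torsion, simple, or Kazhdan.
\end{remark}

\end{document}
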